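# Rational Curves on Anticanonical Calabi–Yau Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Calabi–Yau manifold contains a rational curve whenever it is an anticanonical divisor of a simply connected projective manifold. For threefolds the ambient manifold may be arbitrary. For anticanonical divisors and double covers of Fano manifolds, rational curves of bounded degree cover a subset of codimension at most two. We also show that a smooth ample divisor of dimension at least three without rational curves has ample canonical bundle.

## 1. Introduction

Background on the problem treated here can be found in the introductions of [4][5]. We work over $\mathbf C$. A *Calabi–Yau manifold* is a connected projective manifold with trivial canonical bundle and finite fundamental group.

A long-standing conjecture says that every Calabi–Yau manifold $X$ of positive dimension $n$ contains a rational curve. For $n=2$ this is the theorem of Bogomolov–Mumford and Mori–Mukai [14], so let $n\ge3$. The standard source of Calabi–Yau manifolds is adjunction, where $X$ is a smooth member of $|-K_Y|$ for a projective manifold $Y$. We settle the conjecture for such $X$, assuming no positivity of $-K_Y$:

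*If $Y$ is simply connected, or if $n=3$, then $X$ contains a rational curve* (Theorem 7.2).

More is true when $Y$ is Fano. Then *the rational curves $C\subset X$ with $-K_Y\cdot C\le n+2$ cover a subset of dimension at least $n-2$*, and a similar statement holds for Calabi–Yau double covers of Fano manifolds (Theorem 7.1). The method also shows that *a smooth ample divisor of dimension at least three in a projective manifold either contains a rational curve or has ample canonical bundle* (Theorem 7.3). We do not prove the conjecture for arbitrary Calabi–Yau manifolds.

For threefolds, rational curves were found when the Picard number exceeds 13 [20][8], when there is a nonzero effective divisor which is not ample [17][15], and when there is a nonzero nef divisor which is not ample and the Picard number exceeds 4 [4]. In higher dimension they were found in the presence of certain fibrations [5][2]. All of these results require Picard number at least two. For an explicit $Y$, such as a toric or homogeneous manifold, one can count curves instead. To our knowledge the problem was open even for anticanonical divisors in an arbitrary Fano fourfold. Kollár [3, Appendix] showed that in the Fano case $X$ and $Y$ have the same cone of curves, but this produces no rational curve when the Picard number is one. The recent proof of Kobayashi's canonical ampleness conjecture [16] gives entire curves on $X$, which need not be rational.

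Voisin [19] used rational curves in $Y$ with two distinguished points of contact with $X$ to construct self-correspondences of $X$. Our curves are of this kind, with no other contact points. The contractions in Section 7.2 follow an argument in [19, §2]. Comparing stable maps with tuples of polynomials, the *linear sigma model*, is a technique from the proofs of the mirror theorem [7][13]. We use no mirror formula and no virtual class.

### 1.1. Main Ideas

Suppose first that $Y$ is Fano, and put $L=\mathcal O(X)$.

*Step 1. Two-point curves.* We write the rational curves of minimal degree through a general point of $Y$ as tuples of polynomials. Minimality leaves only one kind of degenerate tuple. Krull's theorem then gives a curve meeting $X$ in at most two points. These curves form an $n$-dimensional family $\pi:U\to Z$, $f:U\to Y$, with sections $a,b$ such that $f^*X=pa+qb$ on the general fiber.

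*Step 2. An inequality.* Put $d=p+q$ and $h_j=\pi_*(f^*L^{j+1})$. The Hodge index theorem shows that $h_1^2-dh_2$ is strictly positive on general surfaces in $Z$. If $X$ has no rational curve, this class equals $-pq(\alpha-\beta)^2$, where $\alpha,\beta$ are the pullbacks of $L$ along $a,b$.

*Step 3. The collision divisor.* The group $\mathbf C^*$ rotates the source curve about $a$ and $b$. The quotient of the linear sigma model by this action provides a big semiample divisor $\Sigma$ on $Z$. Over $\Sigma$, the whole chain of components from $a$ to $b$ is mapped into $X$. If $X$ has no rational curve, then $f(a)=f(b)$ over $\Sigma$, so that $(\alpha-\beta)\cdot\Sigma=0$. For $n\ge3$ this contradicts Step 2.

*Step 4. Removing positivity.* If $X$ has no rational curve, the minimal model program for an arbitrary $Y$ never leaves the smooth category. It reduces the problem to the Fano case, to double covers of Fano manifolds, and to two known cases. A double cover is an ample divisor in a cone, and Steps 1–3 apply to it as well.

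## 2. Set-up

### 2.1. Known results

We use the following facts.

(a) Let $M$ be a Fano manifold of dimension $m\ge 1$. The least anticanonical degree of a rational curve through a general point lies between $2$ and $m+1$. If $f:\mathbf P^1\to M$ has anticanonical degree $e$, then the space of maps agreeing with $f$ at $\infty$ has dimension at least $e$ at $f$ [10, V.1.6, II.3.11, II.1.7].

(b) The cone and contraction theorems hold for projective klt pairs $(V,E)$. In particular, if $K_V+E$ is not nef, then $V$ contains a rational curve [11, Theorem 3.7].

(c) Let $\varphi:Y\to B$ contract a $K_Y$-negative extremal ray of a projective manifold, with all fibers of dimension at most one. Then $B$ is smooth, and $\varphi$ is either a conic bundle or the blow-up of a submanifold of codimension two [1][21, Theorem 1.2].

(d) Every projective K3 surface contains a rational curve [14]. So does every Calabi–Yau manifold of dimension at least three which has a morphism to a projective variety whose general fiber is an elliptic curve [5, Theorem 1.1].

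(e) If $\kappa,\alpha,\beta$ are nef and big classes on a projective variety of dimension $n$, then the numbers $\kappa\alpha^i\beta^{n-1-i}$ are positive and log-concave in $i$ [12, §1.6].

(f) If a morphism from an irreducible variety to projective space has image of dimension at least two, then the preimage of a general hyperplane is irreducible [12, Theorem 3.3.1].

**Lemma 2.1.** *Let $X$ be a projective manifold, and $\psi:X\to X'$ a morphism to a projective variety. Suppose that $\psi$ is generically finite onto its image, and contracts a curve $C$ with $K_X\cdot C\le0$. Then $X$ contains a rational curve.*

Proof: The pullback of an ample divisor is big. So it is numerically equivalent to $A+E$, with $A$ an ample and $E$ an effective $\mathbf Q$-divisor. Then $E\cdot C<0$. For small $\epsilon>0$ the pair $(X,\epsilon E)$ is klt and $(K_X+\epsilon E)\cdot C<0$. Now apply (b). $\square$

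### 2.2. Two-point curves

By an *ample pair* $(Y,X)$ we mean an irreducible projective variety $Y$ of dimension $n+1$ together with a smooth ample Cartier divisor $X$. The smooth locus $Y^\circ$ of $Y$ then contains $X$. We write $L=\mathcal O(X)$, and $s$ for the section defining $X$. Degrees of curves in an ample pair are taken with respect to $L$.

**Definition 2.2.** *A two-point curve is a nonconstant map $f:\mathbf P^1\to Y^\circ$ such that $f^{-1}(X)$ has at most two points and $\deg f^*(K_{Y^\circ}+X)=0$.*

The last condition is automatic in the following examples.

*Example 1.* $Y$ is a Fano manifold and $X\in|-K_Y|$ is smooth.

*Example 2.* Let $M$ be a Fano manifold of dimension $n$, put $H=-K_M$, and let $g\in H^0(M,2H)$ have smooth zero divisor. Form the projective cone
$$Y=\operatorname{Proj}\Big(\bigoplus_{k\ge0}H^0(M,kH)\Big)[w],\qquad \deg w=1 .$$
The complement of the vertex is the total space of $H$, and its canonical bundle is the pullback of $-2H$. The double cover $X=\{w^2=g\}$ of $M$ is a smooth member of the ample system $|\mathcal O(2)|$, and misses the vertex. Thus $K+X$ is trivial away from the vertex.

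### 2.3. Families

**Lemma 2.3.** *Let $(Y,X)$ be an ample pair whose two-point curves of degree at most $d_0$ cover a Zariski dense subset of $Y$. Then there are a connected projective manifold $Z$ of dimension $n$, integers $p,q\ge1$ with $d=p+q\le d_0$, and a family of two-pointed genus zero stable maps*
$$\pi:U\to Z,\qquad a,b:Z\to U,\qquad f:U\to Y,$$
*with the following properties over a dense open set $Z^\circ\subset Z$:*

*(i) $\pi^{-1}(Z^\circ)=\mathbf P^1\times Z^\circ$, with $a=0$, $b=\infty$ and $f^*X=pa+qb$;*

*(ii) $f$ is quasi-finite on $\pi^{-1}(Z^\circ)$.*

Proof: After a change of coordinate, a two-point curve satisfies $f^*X=p[0]+q[\infty]$ with $p\ge1$, $q\ge0$. Those of degree at most $d_0$ form a scheme of finite type. So there is a dominant family $f:\mathbf P^1\times Z^\circ\to Y^\circ$ of them, with $Z^\circ$ smooth and irreducible. At a general point, $df$ is surjective and is nonzero along $\mathbf P^1$. Replacing $Z^\circ$ by a suitable subvariety, we may therefore assume that $\dim Z^\circ=n$.

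Let $D$ be the reduced divisor $f^{-1}(X)$, a union of $\nu\le2$ disjoint sections. Pulling back logarithmic forms gives a nonzero map of line bundles
$$J:\ f^*(K_{Y^\circ}+X)\longrightarrow K_{\mathbf P^1\times Z^\circ}+D .$$
On a fiber $\mathbf P^1$ the source has degree $0$ and the target has degree $\nu-2$. Hence $\nu=2$, and after shrinking $Z^\circ$ the map $J$ vanishes nowhere. In particular $f$ is étale off $D$.

Choose local coordinates on $Y^\circ$ with $X=\{y_0=0\}$. The residue along $a$ of $f^*(dy_0/y_0\wedge dy_1\wedge\dots\wedge dy_n)$ is $p\,(f\circ a)^*(dy_1\wedge\dots\wedge dy_n)$. So $f\circ a:Z^\circ\to X$ is étale, and likewise $f\circ b$. This proves (ii).

The stack of two-pointed genus zero stable maps of degree $d$ is proper, with projective coarse space [6]. It has a finite cover by a scheme [18, Proposition 2.6]. So after replacing $Z^\circ$ by a finite étale cover of an open subset, the family extends over a smooth projective compactification $Z$. $\square$

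We write $C_z=\pi^{-1}(z)$, $f_a=f\circ a$, $f_b=f\circ b$, and denote $f^*L$ again by $L$. On $Z$ we put
$$\alpha=f_a^*L,\qquad \beta=f_b^*L,\qquad h_1=\pi_*(L^2),\qquad h_2=\pi_*(L^3).$$
By (ii), $\alpha$ and $\beta$ are semiample and big. Since $\pi$ is flat, $\pi^{-1}(T)$ is reduced and irreducible for every irreducible subvariety $T$ meeting $Z^\circ$.

## 3. The Linear Sigma Model at a Point

Throughout this section $M$ is a Fano manifold of dimension $m\ge1$, $H=-K_M$, and $D\in|jH|$ with $j=1$ or $2$. Let $y\notin D$ be a general point, and $e$ the least $H$-degree of a rational curve through $y$. By (a), $2\le e\le m+1$.

Choose an even $k$ such that $kH$ is very ample, and a basis $x_0,\dots,x_r$ of its sections such that $x_0$ defines $(k/j)D$. Represent $y$ by a vector $\hat y\in\mathbf C^{r+1}$ with $\hat y_0=1$. A map $f:\mathbf P^1\to M$ of $H$-degree $e$ with $f(\infty)=y$ is given by a unique tuple of polynomials without common zero,
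$$F(t)=(F_0(t),\dots,F_r(t))=\hat y\,t^{ke}+\text{lower terms}. \tag{3.1}$$
Here $F_0=P_F^{\,k/j}$, where $P_F$ is the monic polynomial of degree $je$ with divisor $f^*D$.

By (a), the space of such maps has an irreducible component of dimension at least $e$. Let $V$ be its closure in the affine space of all tuples (3.1). Taking the $(k/j)$-th power is a closed embedding on monic polynomials, so $F\mapsto P_F$ extends to a morphism on $V$.

For $\tau\in\mathbf C$ put $o_\tau=\hat y\,(t-\tau)^{ke}$. We call these tuples *degenerate*. If $o_\tau\in V$, then $P_{o_\tau}=(t-\tau)^{je}$. The variety $V$ is invariant under $F(t)\mapsto\lambda^{ke}F(t/\lambda)$ for $\lambda\in\mathbf C^*$. Letting $\lambda\to0$ shows that $o_0\in V$.

**Lemma 3.1.** *A point of $V$ is either degenerate, or has no common zero and so defines a map of $H$-degree $e$.*

Proof: Write the point as $F=RF'$, where $R$ is a monic polynomial and the entries of $F'$ have no common zero. Choose a disc $\Delta\to V$ centered at $F$ whose other points are maps of degree $e$. It defines a meromorphic map $\mathbf P^1\times\Delta\dashrightarrow M$. The common zeros of its entries are the points $(\tau,0)$ with $R(\tau)=0$. They are isolated, so each is a point of indeterminacy.

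Resolve the map by blowing up. The new central fiber has total degree $e$. It consists of the original $\mathbf P^1$, mapped by $F'$, and one connected tree of rational curves attached at each root of $R$. No tree is mapped to a point, since otherwise the map would have been regular at that root.

If $F'$ is nonconstant, it passes through $y$ and so has degree at least $e$. Then there is no tree, and $R=1$. If $F'$ is constant, then $F'=\hat y$. The image of each tree now contains a rational curve through $y$, and so has degree at least $e$. Hence $R$ has a single root. $\square$

**Proposition 3.2.**

*(i) If $j=1$, there is a map $f:\mathbf P^1\to M$ of $H$-degree $e$ through $y$ such that $f^{-1}(D)$ has at most two points.*

*(ii) In Example 2, with $D=\{g=0\}$, every point of the fiber $H_y$ outside $X$ lies on a two-point curve of degree $2e$.*

Proof: (i) Let $V'\subset V$ be the locus where $t^{e-1}$ divides $P_F$. It is defined by $e-1$ equations and contains $o_0$. By Krull's theorem it has positive dimension. Since $e\ge2$, its only degenerate point is $o_0$. By Lemma 3.1, any other point of $V'$ is a map with $P_F=t^{e-1}(t-\rho)$ for some $\rho$.

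(ii) Fix $c\ne\pm1$, and let $A\cong\mathbf C^e$ be the space of polynomials $\omega=ct^e+\text{lower terms}$. Let $V'\subset V\times A$ be the locus where $t^{2e-1}$ divides $\omega^2-P_F$. It is defined by $2e-1$ equations in a variety of dimension at least $2e$, and contains $(o_0,ct^e)$. So it has positive dimension.

Suppose that $(o_\tau,\omega)\in V'$. Then $t^{2e-1}$ divides the product of
$$\omega-(t-\tau)^e\qquad\text{and}\qquad\omega+(t-\tau)^e .$$
Each factor has degree exactly $e$. So both are divisible by $t^{e-1}$, and one is divisible by $t^e$. As $e\ge2$, their difference vanishes at $0$, which gives $\tau=0$. It follows that $\omega=ct^e$.

Hence $V'$ has a point $(F,\omega)$ for which $F$ defines a map $f$ of $H$-degree $e$. Choose an isomorphism $f^*H\cong\mathcal O(e)$ under which $f^*g=P_F$. Then $\pm\omega$ are sections of $f^*H$, that is, lifts of $f$ to the total space of $H$. Under either lift, the equation of $X$ pulls back to
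$$\omega^2-P_F=(c^2-1)\,t^{2e-1}(t-\rho).$$
So both lifts are two-point curves of degree $2e$. At $t=\infty$ they pass through the points of $H_y$ with $w^2=c^2g(y)$. As $c$ varies, these are all the points of $H_y$ outside $X$. $\square$

## 4. The Hodge Index Inequality

In this section and the next we fix a family as in Lemma 2.3, with $n\ge2$.

**Lemma 4.1.** *If $\kappa_1,\dots,\kappa_{n-2}$ are big semiample divisor classes on $Z$, then*
$$(h_1^2-d\,h_2)\cdot\kappa_1\cdots\kappa_{n-2}>0 .$$

Proof: Intersect general members of free multiples of the $\kappa_i$. By (f) we get a smooth irreducible surface $T$ meeting $Z^\circ$. Since $\pi$ is flat, the formation of the $h_j$ commutes with restriction to $T$. So we may work on the irreducible threefold $U_T=\pi^{-1}(T)$.

The map $f$ contracts only finitely many prime divisors of $U_T$, because they all lie over $T\setminus Z^\circ$. Pick one point in the image of each. By Lemma 2.3(ii), a point of $Y$ lies on $f(C_z)$ for only finitely many $z\in Z^\circ$. So there is a fiber $C$ over $T\cap Z^\circ$ such that $f(C)$ misses the chosen points. Then no divisor of $U_T$ is mapped into $f(C)$.

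For large $k$, the sections of $L^k$ vanishing on $f(C)$ embed $Y\setminus f(C)$. Let $S\subset U_T$ be the zero set of a general such section. By (f), $S$ is irreducible outside $f^{-1}(f(C))$, and that set contains no surface. Hence $S$ is an irreducible surface containing $C$. Its class is a positive multiple of $L$.

Put $\Theta=dL-\pi^*h_1$, and let $A$ be ample on $T$. Since $\pi_*L=d$, we have
$$(\pi^*A)^2\cdot L=d\,A^2>0,\qquad \Theta\cdot\pi^*A\cdot L=A\cdot(dh_1-dh_1)=0 .$$
Moreover $\Theta\cdot C=d^2$, so $\Theta$ is not numerically trivial on $S$. The Hodge index theorem on a resolution of $S$ now gives
$$0>\Theta^2\cdot L=d\,(d\,h_2-h_1^2)\cdot T.\qquad\square$$

## 5. The Collision Divisor

Choose $k$ such that $L^k$ is very ample, and a basis of its sections beginning with $x_0=s^k$. Let $N$ be the projective space of tuples $F=(F_0,\dots,F_r)$ of polynomials of degree at most $kd$, with one entry for each basis element. Let $\mathbf C^*$ act on tuples by
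$$(\lambda F)(t)=\lambda^{-kp}F(\lambda t),$$
and let $Q=N^{ss}/\!/\mathbf C^*$ be the projective quotient. The linear form
$$\sigma(F)=\text{the coefficient of }t^{kp}\text{ in }F_0$$
is invariant. So points with $\sigma\ne0$ are semistable, and a power $\sigma^l$ descends to a section of an ample line bundle on $Q$.

For $z\in Z^\circ$, the map $f|_{C_z}$ is given by a tuple $F$ with $F_0=c\,t^{kp}$, $c\ne0$. The constant and leading coefficients of $F$ are nonzero vectors, of weights $-kp<0$ and $kq>0$. Hence $F$ is stable, and we obtain a morphism $\phi:Z^\circ\to Q$. Two points with the same image give maps which differ by a rescaling of $t$, so they have the same image under $f_a$. Thus $\phi$ is quasi-finite.

After blowing up $Z$ outside $Z^\circ$ and pulling back the family, we may assume that $\phi$ extends to $Z$.

**Definition 5.1.** *The collision divisor $\Sigma\subset Z$ is the zero divisor of $\phi^*\sigma^l$. We denote its class by $\kappa$.*

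Since $\phi$ is generically finite, $\kappa$ is semiample and big.

**Lemma 5.2.** *If $z\in\Sigma$, then $C_z\cap f^{-1}(X)$ is connected.*

Proof: Choose a disc $\Delta\to Z$ centered at $z$ whose other points lie in $Z^\circ$, and let $U_\Delta$ be the induced family. It is a normal surface.

We first show that each component $C'$ of the chain joining $a$ to $b$ in $C_z$ is mapped into $X$. Suppose that $f(C')\not\subset X$. After shrinking $\Delta$, choose a section $u$ of $U_\Delta$ through a general point of $C'$. Stabilizing the family of curves with the markings $a,u,b$ gives a morphism $U_\Delta\to\mathbf P^1\times\Delta$ which sends them to $0,1,\infty$. Since $C'$ lies on the chain from $a$ to $b$, it is the component of $C_z$ which is not contracted.

In this coordinate, $f$ is given by tuples $F(t,\epsilon)$ which are holomorphic in $\epsilon\in\Delta$. Dividing by a power of $\epsilon$, we may assume that $F(t,0)$ is not identically zero. At a general point of $C'$, it then represents $f|_{C'}$. As $f(C')\not\subset X$, the entry $F_0(t,0)$ is not identically zero. But $F_0(t,\epsilon)=c(\epsilon)t^{kp}$, and therefore $\sigma(F(\cdot,0))=c(0)\neq0$.

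So $F(\cdot,0)$ is semistable. For $\epsilon\ne0$, the image of $F(\cdot,\epsilon)$ in $Q$ is the value of $\phi$. By continuity, the image of $F(\cdot,0)$ is $\phi(z)$. This contradicts $z\in\Sigma$.

It remains to exclude a connected component $K$ of $C_z\cap f^{-1}(X)$ containing neither $a$ nor $b$. On $U_\Delta$, the only horizontal components of $f^*X$ are $a$ and $b$. So $K$ would be the support of a nonzero effective Cartier divisor $G_K$ which agrees with $f^*X$ near $K$. Then $G_K^2=G_K\cdot L\ge0$. But $G_K$ is supported on a proper part of the connected fiber $C_z$, so $G_K^2<0$ by Zariski's lemma. $\square$

## 6. From Two-Point Curves to Rational Curves

**Theorem 6.1.** *Let $(Y,X)$ be an ample pair with $n=\dim X\ge3$. Suppose that its two-point curves of degree at most $d_0$ cover a Zariski dense subset of $Y$. Let $W$ be the union of the rational curves in $X$ of degree at most $d_0$. Then $W$ is nonempty and $\dim W\ge n-2$.*

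Proof: The set $W$ is closed, by properness of the spaces of stable maps. Suppose that it is empty or has dimension at most $n-3$. Take a family as in Lemma 2.3, modified as in Section 5.

On $U$ we have $f^*X=pa+qb+G$, where $G$ is effective and no component of $G$ dominates $Z$. Therefore
$$h_1=p\alpha+q\beta+\Gamma,\qquad h_2=p\alpha^2+q\beta^2+\pi_*(G\cdot L^2), \tag{6.1}$$
where $\Gamma=\pi_*(G\cdot L)$.

The divisor $\Gamma$ is a combination of the $\pi(G_i)$, where $G_i$ runs over the components of $G$ whose general fiber over $\pi(G_i)$ has positive degree. For such a component, the image of $G_i$ in $Z\times Y$ has positive-dimensional fibers over every point of $\pi(G_i)$. So for each $z\in\operatorname{Supp}\Gamma$, some component of $C_z$ is mapped onto a curve in $X$.

Now let $z\in\Sigma$ with $f_a(z)\notin W$. By Lemma 5.2, the image of $C_z\cap f^{-1}(X)$ is connected. It is either a point or a union of rational curves of degree at most $d$, and it contains $f_a(z)$. Hence it is a point. We conclude that
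$$z\in\Sigma,\ \ f_a(z)\notin W\quad\Longrightarrow\quad f_a(z)=f_b(z),\ \ z\notin\operatorname{Supp}\Gamma. \tag{6.2}$$

The intersection $\Lambda$ of $n-2$ general members of a very ample system $|L^k|$ is disjoint from $W$. A positive multiple of $\kappa\alpha^{n-2}$ is represented by a one-cycle on $\Sigma\cap f_a^{-1}(\Lambda)$. So (6.2) gives
$$(\alpha-\beta)\cdot\kappa\alpha^{n-2}=0,\qquad \Gamma\cdot\kappa\alpha^{n-2}=0. \tag{6.3}$$
Exchanging $a$ and $b$, we also get $(\alpha-\beta)\cdot\kappa\beta^{n-2}=0$.

Put $\mu_i=\kappa\alpha^i\beta^{n-1-i}$ for $0\le i\le n-1$. We have just seen that $\mu_0=\mu_1$ and $\mu_{n-2}=\mu_{n-1}$. By (e), the ratios $\mu_{i+1}/\mu_i$ are nonincreasing. The first and the last are $1$, so all the $\mu_i$ have a common value $\mu>0$.

Let $\eta=\kappa\alpha^{n-3}$. By (f), a positive multiple of $\eta$ is the class of an irreducible surface. From (6.1) and (6.3),
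$$(h_1-d\alpha)\cdot\alpha\cdot\eta=0,\qquad \alpha^2\cdot\eta=\mu>0 .$$
The Hodge index theorem on that surface gives $(h_1-d\alpha)^2\cdot\eta\le0$. Hence
$$h_1^2\cdot\eta=d^2\mu+(h_1-d\alpha)^2\cdot\eta\le d^2\mu .$$
On the other hand, $G$ is effective and $L,\kappa,\alpha$ are nef. So (6.1) gives
$$h_2\cdot\eta\ge p\,\mu_{n-1}+q\,\mu_{n-3}=d\mu .$$
Thus $(h_1^2-d\,h_2)\cdot\eta\le0$, contradicting Lemma 4.1. $\square$

## 7. Applications

### 7.1. Fano manifolds and their double covers

**Theorem 7.1.** *Let $n\ge3$.*

*(i) Let $Y$ be a Fano manifold of dimension $n+1$, and let $X\in|-K_Y|$ be smooth. Then the rational curves $C\subset X$ with $-K_Y\cdot C\le n+2$ cover a closed subset of dimension at least $n-2$.*

*(ii) Let $M$ be a Fano manifold of dimension $n$, and let $\rho:X\to M$ be the double cover branched along a smooth member of $|-2K_M|$. Then the rational curves $C\subset X$ with $-\rho^*K_M\cdot C\le n+1$ cover a closed subset of dimension at least $n-2$.*

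Proof: By Proposition 3.2, Theorem 6.1 applies to Example 1 with $d_0=n+2$, and to Example 2 with $d_0=2(n+1)$. In Example 2 we have $L|_X=-2\rho^*K_M$. $\square$

The dimension bound is attained. A general quintic threefold has only finitely many rational curves of degree at most five [9].

### 7.2. Arbitrary anticanonical divisors

**Theorem 7.2.** *Let $X$ be a Calabi–Yau manifold of dimension $n\ge3$ which is an anticanonical divisor of a projective manifold $Y$. Suppose that $Y$ is simply connected, or that $n=3$. Then $X$ contains a rational curve.*

Proof: Suppose that $X$ contains none, and choose $Y$ as in the statement with least Picard number. The divisor $K_Y=-X$ is not nef. Let $\varphi:Y\to B$ be the contraction of a $K_Y$-negative extremal ray. Then $X$ is $\varphi$-ample, so it meets each positive-dimensional fiber in codimension at most one. In particular, if $\varphi|_X$ is finite, then (c) applies.

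*Case 1: $\varphi$ is birational.* An exceptional divisor of $\varphi$ is negative on the ray, so $X$ is not exceptional. Hence $\varphi|_X$ is generically finite, and by Lemma 2.1 it is finite. By (c), $\varphi$ is the blow-up of the manifold $B$ along a submanifold of codimension two.

The nontrivial fibers $\ell$ satisfy $X\cdot\ell=1$ and do not lie in $X$. So $X$ meets each of them transversally in one point, and $\varphi$ embeds $X$ in $B$ as a member of $|-K_B|$. Since $\pi_1(B)=\pi_1(Y)$, this contradicts the choice of $Y$.

*Case 2: the general fiber $M$ of $\varphi$ has dimension $m\ge2$.* Then $M$ is Fano, and $X\cap M$ is a smooth member of $|-K_M|$. If $m=2$, then $X$ is fibered in elliptic curves. If $m=3$, then $X\cap M$ is a K3 surface. Both are excluded by (d). The case $m\ge4$ is excluded by Theorem 7.1(i).

*Case 3: the general fiber of $\varphi$ is $\mathbf P^1$.* Then $\varphi|_X$ has degree two, and it is finite by Lemma 2.1. By (c), $B$ is smooth. So $X$ is a double cover of $B$ with smooth branch divisor $D$, and the Hurwitz formula gives $D\equiv-2K_B$.

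We claim that $D\neq0$. If $Y$ is simply connected, then so is $B$, because $\varphi$ has connected fibers. The claim then follows from the connectedness of $X$.

Suppose instead that $n=3$. The groups $H^i(\mathcal O_B)$ inject into $H^i(\mathcal O_X)$, so they vanish for $i=1,2$. For $i=3$, the injection factors through the first arrow of the exact sequence
$$H^3(\mathcal O_Y)\to H^3(\mathcal O_X)\to H^4(K_Y)\to H^4(\mathcal O_Y)=0 .$$
The two middle terms are one-dimensional, so that arrow is zero. Hence $\chi(\mathcal O_B)=1$. As $\chi(\mathcal O_X)=0$, the cover is not étale. This proves the claim.

It follows that $K_B$ is not nef. Let $\psi:B\to B'$ contract a $K_B$-negative extremal ray. By Lemma 2.1 applied to $X\to B'$, the map $\psi$ is not birational. Its general fiber $M'$ is therefore a Fano manifold of dimension $m'\ge1$.

The preimage of $M'$ in $X$ is a double cover branched along a smooth member of $|-2K_{M'}|$, since numerical and linear equivalence agree on a Fano manifold. If $m'=1$, then $X$ is fibered in elliptic curves. If $m'=2$, then $X$ contains a K3 surface. Both are excluded by (d). The case $m'\ge3$ is excluded by Theorem 7.1(ii). $\square$

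Rationally connected manifolds are simply connected. So the theorem covers every Calabi–Yau anticanonical divisor of dimension at least three in a rationally connected manifold, the class considered in [19].

### 7.3. Ample divisors

**Theorem 7.3.** *Let $X$ be a smooth ample divisor of dimension $n\ge3$ in a projective manifold $Y$. If $X$ contains no rational curve, then $K_Y+X$ is ample. In particular $K_X$ is ample.*

Proof: Suppose that $K_Y+X$ is not ample. By the cone theorem, $\overline{NE}(Y)$ is generated by finitely many $K_Y$-negative extremal rays together with the part where $K_Y+\frac12X\ge0$. On the nonzero classes of that part, $K_Y+X$ is positive. So one of the rays $R$ satisfies $(K_Y+X)\cdot R\le0$. Let $\varphi$ be its contraction.

Suppose first that $\varphi$ is of fiber type and $(K_Y+X)\cdot R=0$. A general fiber $M$ is Fano, and $X\cap M\in|-K_M|$. By Proposition 3.2(i), two-point curves of degree at most $n+2$ cover a dense subset of $Y$. Theorem 6.1 then gives a rational curve in $X$, a contradiction.

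In the remaining cases $\varphi|_X$ is finite. If $(K_Y+X)\cdot R<0$, this is because $K_X$ is nef by (b). If $\varphi$ is birational, it follows from Lemma 2.1, as the ample divisor $X$ is not exceptional. So the fibers of $\varphi$ have dimension at most one, and (c) applies.

If $\varphi$ is a blow-up, let $P$ be its exceptional divisor. If it is a conic bundle, in which case $(K_Y+X)\cdot R<0$, let $P=Y$. In both cases $X$ has degree one on the fibers of $\varphi|_P$. Thus $P$ is a $\mathbf P^1$-bundle of dimension at least three, and $X\cap P$ is an ample section. Then $b_2(X\cap P)=b_2(P)-1$, contradicting the Lefschetz hyperplane theorem. $\square$

### 7.4. Zero loci

**Corollary 7.4.** *Let $M$ be a projective manifold, $E$ a globally generated vector bundle, and $L$ an ample line bundle with $K_M+\det E+L=0$. Let $X$ be the zero locus of a transverse section of $E\oplus L$, nonempty and of dimension $n\ge3$. Then rational curves of $L$-degree at most $n+2$ cover a subset of $X$ of dimension at least $n-2$.*

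Proof: Keep the section of $L$ fixed and vary the section of $E$. The zero locus of a general section of $E$ is smooth, and each of its components is Fano with anticanonical bundle $L$. The section of $L$ cuts out a smooth divisor on it, since transversality is an open condition. So the assertion holds for a general section of $E$, by Theorem 7.1(i).

The loci covered by rational curves of degree at most $n+2$ form a proper family over $H^0(E)$. The assertion for $X$ follows by semicontinuity of fiber dimension. $\square$

## 8. Concluding Remarks

### 8.1. The hypotheses

The connectedness of $X$ in Theorem 7.2 is essential to the method. Every Calabi–Yau manifold $X$ is a component of the anticanonical divisor $X\times\{0,\infty\}$ of $X\times\mathbf P^1$. So the statement for disconnected divisors is the full conjecture.

The hypothesis on $Y$ was used only to exclude an étale double cover in Case 3. That case does occur. If $X$ has a free involution changing the sign of its volume form, then $X$ is an anticanonical divisor of $(X\times\mathbf P^1)/(\mathbf Z/2)$, where the group acts on $\mathbf P^1$ by $t\mapsto1/t$. Our argument gives nothing for this embedding.

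### 8.2. Further questions

Theorem 6.1 places no condition on the singularities of $Y$ away from $X$. It therefore applies to singular Fano varieties as soon as one finds a covering family of two-point curves in their smooth locus. We have done this only for the cones of Example 2.

The proof produces actual curves, and says nothing about their virtual number. We do not know whether every $X$ in Theorem 7.1 has a nonzero genus zero Gromov–Witten invariant of positive degree. For $n=3$, we also do not know whether it always contains infinitely many rational curves.
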